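# Prescribing the Chern–Ricci form on a symplectic manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** On a symplectic manifold of dimension at least four, every closed 2-form representing $2\pi c_1$ is the Chern–Ricci form of a smooth compatible almost complex structure. Hence every closed symplectic manifold carries an almost Kähler metric of constant Hermitian scalar curvature. It carries a Chern–Einstein one exactly when $c_1$ is a multiple of the symplectic class. On a closed manifold the solutions are dense in the $C^{1/2}$ topology, the exponent $1/2$ is optimal, and the regular solutions form a weakly contractible space.

## 1. Introduction

Let $(M,\omega)$ be a connected symplectic manifold of dimension $2n\ge4$, without boundary. Let $\mathcal J$ be the space of smooth compatible almost complex structures, with the $C^\infty$ topology. Each $J\in\mathcal J$ defines an almost Kähler metric $g_J=\omega(\cdot,J\cdot)$. Its *Chern connection* is the unique connection that preserves $\omega$ and $J$ and whose torsion is $J$-antilinear in each argument.

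The induced connection on $K_J^{-1}=\Lambda^n_{\mathbb C}(TM,J)$ has curvature $-i\rho_J$. The *Chern–Ricci form* $\rho_J$ represents $2\pi c_1(M,\omega)$. The *Hermitian scalar curvature* $s_J$ is defined by
$$s_J\,\omega^n=2n\,\rho_J\wedge\omega^{n-1}.$$

We solve the symplectic analogue of Calabi's problem: with $\omega$ fixed, which representatives of $2\pi c_1$ are of the form $\rho_J$? This settles two existence problems for canonical almost Kähler metrics, both arising from conditions discussed by Apostolov and Drăghici [AD, §7].

* **Constant Hermitian scalar curvature.** Donaldson [D], extending work of Fujiki, showed that $s_J$ is a moment map for the action of the Hamiltonian group on $\mathcal J$. Does every closed symplectic manifold admit a $J$ with $s_J$ constant? Lejmi and Upmeier [LU, Existence Problem 5.2] posed the weaker problem in which a conformal change of $g_J$ is also allowed.
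* **Chern–Einstein metrics.** If $2\pi c_1=c[\omega]$, is there a $J$ with $\rho_J=c\,\omega$? Della Vedova [DV] notes the lack of any general existence result outside the Kähler case, and suggests that there may be topological constraints.

### Previous results

For integrable structures, Yau [Y] prescribed the Ricci form by varying the Kähler form. Kähler–Einstein metrics exist under the hypotheses of the theorems of Aubin, Yau, Chen–Donaldson–Sun and Tian. To my knowledge, all earlier non-integrable existence results use symmetry or start from a known solution:

* locally homogeneous examples, due to Vezzoni [Vez], Della Vedova [DV], Alekseevsky–Podestà [AP] and Della Vedova–Gatti [DG];
* Lejmi's explicit examples and deformation theorems [L1, L2];
* Vernier's smoothings of constant scalar curvature Kähler orbifold surfaces [Ver];
* the solution of the conformal problem for certain ruled manifolds, and when the total Hermitian scalar curvature is nonpositive [LU].

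For structures invariant under a compact Hamiltonian group there is a Futaki obstruction [L1, KL]. The almost Kähler Calabi–Yau equation of [TWY] is a different problem, in which $J$ is fixed and $\omega$ varies.

### New results

Write $\kappa(J)$ for the isomorphism class of $K_J^{-1}$ as a Hermitian line bundle with connection $\nabla$. For a real 1-form $\beta$, let $\kappa(J)+\beta$ be the class of $\nabla-i\beta$. Adding $\beta$ leaves the class unchanged exactly when $\beta$ is closed with periods in $2\pi\mathbb Z$.

**Theorem A.** *Let $M$ be closed. For every $J_0\in\mathcal J$, every smooth 1-form $\beta$ and every $\varepsilon>0$, there is $J\in\mathcal J$ with*
$$\kappa(J)=\kappa(J_0)+\beta,\qquad \|J-J_0\|_{C^{1/2}}<\varepsilon .$$
*In particular $\rho_J=\rho_{J_0}+d\beta$, so every closed 2-form representing $2\pi c_1$ is a Chern–Ricci form. If a finite group preserves $\omega$, $J_0$ and $\beta$, then $J$ can be chosen invariant.*

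**Corollary B.** *Let $M$ be closed.*

1. *A smooth function $f$ equals $s_J$ for some $J\in\mathcal J$ if and only if $\int_M f\omega^n=4\pi n\,c_1\cdot[\omega]^{n-1}$. In particular, some $J$ has constant Hermitian scalar curvature.*
2. *There is $J\in\mathcal J$ with $\rho_J=c\,\omega$ if and only if $2\pi c_1=c[\omega]$.*
3. *There is $J\in\mathcal J$ whose Chern connection has holonomy in $SU(n)$ if and only if $c_1=0$ in $H^2(M;\mathbb Z)$.*

For example, the monotone one-point blow-up of $\mathbb{CP}^2$ has Chern–Einstein almost Kähler metrics. It has no Kähler–Einstein metric and no toric Chern–Einstein metric [L2, §4]. So "finite" cannot be replaced by "compact" in Theorem A.

Let $\mathfrak k(J)$ be the space of divergence-free vector fields $V$ for which $\mathcal L_VJ$ is $g_J$-skew. Call $J$ *regular* if $\mathfrak k(J)=0$. On a closed manifold this says that the linearization of $\kappa$ at $J$ is onto (see §2).

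**Theorem C.** *Let $\rho$ be a closed 2-form representing $2\pi c_1$, and put $\mathcal J_\rho=\{J\in\mathcal J:\rho_J=\rho\}$.*

1. *If $M$ is closed and $\theta>1/2$, then $\mathcal J_\rho$ is closed in $\mathcal J$ for the $C^\theta$ topology. Thus the exponent in Theorem A is optimal.*
2. *If $M$ is closed, the regular elements of $\mathcal J_\rho$ form a nonempty, weakly contractible space.*
3. *If $M$ is noncompact, then for every $J_0\in\mathcal J$ and every continuous function $\varepsilon>0$ there is $J\in\mathcal J_\rho$ with $|J-J_0|<\varepsilon$ pointwise.*

### Method

The proof combines two mechanisms from the work of Cavenaghi, do Ó and Sperança [CdS] on the equivariant Kazdan–Warner problem.

The first [CdS, Lemma 3.11] is a rapid volume-preserving oscillation of the metric along the level sets of a function. The linear curvature term cancels, and a quadratic term survives. We use two such oscillations, a stretch and a shear, a quarter period apart as in Nash's twist [N]. The surviving term is then a prescribed 1-form, with no sign restriction.

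The second [CdS, §2], which goes back to Kazdan–Warner [KW] and Fischer–Marsden [FM], is local surjectivity in $L^p$ at a generic structure.

To join them, we perform the oscillation by a pointwise map $\Phi$, defined on all structures at once, such that
$$\kappa(\Phi J)=\kappa(J)+\beta+R(J).$$
The error $R$ is small as a nonlinear differential operator. It can therefore be removed by an inverse function argument at the original structure, with constants independent of the frequency.

We use standard $L^p$ and Schauder theory for strongly elliptic systems [M, Ch. 6]. Integrals are taken against $\omega^n/n!$. The manifold $M$ is closed until §7.3.

## 2. The Chern connection in Darboux coordinates

Take Darboux coordinates $u=(x,y)$ with $\omega=\sum dx_i\wedge dy_i$, and let $I=\begin{pmatrix}0&-1\\1&0\end{pmatrix}$. For an endomorphism field $Q$ put $\operatorname{div}Q=\sum_{i,j}\partial_iQ^i_j\,du^j$. All traces are real.

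Equivalent forms of the next formula are known; see [L1, GST].

**Lemma 1.** *Suppose $J=SIS^{-1}$, where $S$ is a smooth $Sp(2n,\mathbb R)$-valued function. In the trivialization of $K_J^{-1}$ given by the unitary frame $S$, the connection is $d-i\alpha$, where*
$$2\alpha=\operatorname{tr}(IS^{-1}dS)+\operatorname{div}J. \tag{1}$$

*Proof.* Write the Chern connection as $\partial_X+\Gamma_X$, with $\Gamma_X\in\mathfrak{sp}(2n,\mathbb R)$. Its matrix in the frame $S$ is $S^{-1}dS+S^{-1}\Gamma S$. Hence $2\alpha=\operatorname{tr}(IS^{-1}dS)+\operatorname{tr}(J\Gamma)$.

The torsion map $Y\mapsto\Gamma_XY-\Gamma_YX$ is $J$-antilinear. So both it and its composite with $J$ are traceless. Since $\operatorname{tr}\Gamma_X=0$, for every $X$ we get
$$\operatorname{tr}(Y\mapsto\Gamma_YX)=0,\qquad \operatorname{tr}(J\Gamma_X)=\operatorname{tr}(Y\mapsto J\Gamma_YX).$$
As $J$ is parallel, $J\Gamma_YX=(\partial_YJ)X+\Gamma_YJX$. Taking the trace in $Y$ gives $\operatorname{tr}(J\Gamma_X)=(\operatorname{div}J)(X)$. ∎

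### Siegel coordinates

Compatible complex structures on $\mathbb R^{2n}$ correspond bijectively to pairs $(B,H)$ of symmetric $n\times n$ matrices with $H>0$, through
$$J=\begin{pmatrix}BH&-H^{-1}-BHB\\ H&-HB\end{pmatrix}=SIS^{-1},\qquad S=\begin{pmatrix}1&B\\0&1\end{pmatrix}\begin{pmatrix}H^{-1/2}&0\\0&H^{1/2}\end{pmatrix}. \tag{2}$$
The lower left block of $S^{-1}dS$ is zero, and the upper right block is $H^{1/2}(dB)H^{1/2}$. In this frame, (1) becomes
$$2\alpha=\operatorname{tr}(H\,dB)+\operatorname{div}J,\qquad \rho_J=d\alpha. \tag{3}$$

### The linearization

Let $\mathcal Z\to M$ be the bundle of compatible complex structures, so that $\mathcal J$ is its space of sections. For $J\in\mathcal J$, let $E_J$ be the bundle of $g_J$-symmetric endomorphisms anticommuting with $J$. It is also the vertical tangent bundle of $\mathcal Z$ along $J$. The map
$$h\mapsto J_h=e^hJe^{-h}=e^{2h}J$$
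is a diffeomorphism $E_J\to\mathcal Z$.

The map $e^h:(TM,J)\to(TM,J_h)$ is unitary. Comparing the connections through it defines a global 1-form $A_J(h)$ with
$$\kappa(J_h)=\kappa(J)+A_J(h). \tag{4}$$
Applying (1) to the frames $S$ and $e^hS$ gives, in any Darboux chart,
$$2A_J(h)=\operatorname{tr}(Je^{-h}de^h)+\operatorname{div}(J_h-J).$$
Since $\operatorname{tr}(Jh)=0$, the derivative of $A_J$ at $0$ is
$$L_Jh=\operatorname{div}(hJ)-\tfrac12\operatorname{tr}(h\,dJ).$$
This is a form of Mohsen's variation formula; see [Ver, §2.3]. For a function $\phi$,
$$L_J(\phi h)=\phi L_Jh+d\phi\circ hJ. \tag{5}$$

In coordinates, $\mathcal L_VJ=\partial_VJ+J\,DV-DV\,J$. Integration by parts therefore gives
$$\int (L_Jh)(V)=\int\operatorname{tr}(h\,P_JV),\qquad P_JV:=-\tfrac12\operatorname{sym}_{g_J}(\mathcal L_VJ)\in E_J. \tag{6}$$
Thus $\mathfrak k(J)=\{V:P_JV=0,\ \operatorname{div}V=0\}$.

In a unitary frame, $E_J$ consists of the maps $w\mapsto Q\bar w$ with $Q$ complex symmetric. Such a map can send a given nonzero vector to any vector. Hence the symbol $h\mapsto\xi\circ hJ$ of $L_J$ is onto for $\xi\ne0$, and $P_J$ has injective symbol. It follows that
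$$\|V\|_{W^{1,2}}\le C\big(\|P_JV\|_{L^2}+\|V\|_{L^2}\big), \tag{7}$$
and that $\ker P_J$ is a finite-dimensional space of smooth fields.

## 3. Corrugation

An *affine operator* is a map $R:\mathcal J\to\Omega^1(M)$ that locally has the form
$$R(J)=R^0(u,J)+\sum_iR^i(u,J)\,\partial_iJ$$
with smooth coefficients. Fix a finite atlas of relatively compact charts. For compact $\mathcal K\subset\mathcal Z$, let $|R|_{\mathcal K}$ be the supremum over $\mathcal K$ of the coefficients and of their first derivatives *in the fibre variable $J$*. No derivatives in $u$ are included.

A family $R_\lambda$ is *negligible* if $|R_\lambda|_{\mathcal K}\to0$ as $\lambda\to\infty$, for every compact $\mathcal K$. By the chain rule, if $R_\lambda$ is negligible and $\Phi:\mathcal Z\to\mathcal Z$ is a fixed smooth map covering the identity, then $R_\lambda\circ\Phi$ is negligible.

In the coordinates (2), define for $\sigma\in\mathbb R$ and $\tau\ge0$
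$$T_{\sigma,\tau}(B,H)=\big(B-\sigma\,vv^T,\ H+\tau\,e_2e_2^T\big),\qquad v=e_2-\frac{H_{12}}{H_{11}}e_1 .$$
This is where $n\ge2$ is used. The $y_1$-row of $J$ is $(e_1^TH,\,-e_1^THB)$. Since $e_1^Te_2=0$ and $e_1^THv=0$, this row is unchanged:
$$dy_1\circ T_{\sigma,\tau}J=dy_1\circ J. \tag{8}$$

Let $U$ be a Darboux chart. Take $a,\chi\in C_c^\infty(U)$ with $\chi\ge0$ and $\chi=1$ on $\operatorname{supp}a$. For $0<\delta\le1$ and $\lambda\ge1$, put
$$\sigma=4\delta\lambda^{-1/2}a\cos(\lambda y_1),\qquad \tau=\delta\lambda^{-1/2}\chi\,\big(1+\sin(\lambda y_1)\big). \tag{9}$$
Define $\mathcal C_\lambda:\mathcal Z\to\mathcal Z$ to be $T_{\sigma(u),\tau(u)}$ on the fibre over $u\in U$, and the identity elsewhere. This map is smooth, and it tends to the identity uniformly on compact sets as $\lambda\to\infty$.

**Proposition 2.** *There is a negligible family $R_\lambda$, with coefficients supported over $\operatorname{supp}\chi$, such that for all $J\in\mathcal J$,*
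$$\kappa(\mathcal C_\lambda J)=\kappa(J)+\delta^2a\,dy_1+R_\lambda(J).$$

*Proof.* Let $J'=\mathcal C_\lambda J$ have coordinates $(B',H')$. The frames (2) of $J$ and $J'$ agree outside $\operatorname{supp}\chi$. So $S'S^{-1}$ extends by the identity to a global unitary isomorphism, and $\kappa(J')=\kappa(J)+(\alpha'-\alpha)$.

Write $\equiv$ for equality modulo differentials of functions compactly supported in $U$. Using $v^Te_2=1$, we find
$$\begin{aligned}
\operatorname{tr}(H'dB')-\operatorname{tr}(H\,dB)&\equiv-\operatorname{tr}(B'dH')+\operatorname{tr}(B\,dH)\\
&=-B_{22}\,d\tau+\sigma\,v^T(dH)v+\sigma\,d\tau\\
&\equiv\tau\,dB_{22}+\sigma\,v^T(dH)v+\sigma\,d\tau .
\end{aligned}$$
Since $\chi=1$ on $\operatorname{supp}a$,
$$\sigma\,d\tau=4\delta^2a\cos^2(\lambda y_1)\,dy_1\equiv2\delta^2a\,dy_1-\delta^2\lambda^{-1}\sin(2\lambda y_1)\,da .$$
By (3), the asserted identity holds with
$$2R_\lambda(J)=\tau\,dB_{22}+\sigma\,v^T(dH)v-\delta^2\lambda^{-1}\sin(2\lambda y_1)\,da+\operatorname{div}(J'-J).$$
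The first three terms are negligible by (9).

For the last term, write $J'-J=\Psi(J,\sigma,\tau)$, where $\Psi$ is smooth and $\Psi(J,0,0)=0$. By (8), the $y_1$-row of $\Psi$ vanishes. Hence no derivative in $y_1$ occurs in
$$\operatorname{div}(J'-J)=\sum_{i:\,u^i\ne y_1}\ \sum_j\Big(D_J\Psi^i_j\cdot\partial_iJ+\partial_\sigma\Psi^i_j\,\partial_i\sigma+\partial_\tau\Psi^i_j\,\partial_i\tau\Big)du^j .$$
For these $i$, both $\partial_i\sigma$ and $\partial_i\tau$ are $O(\lambda^{-1/2})$. On compact sets, $D_J\Psi$ and $D_J^2\Psi$ are $O(|\sigma|+|\tau|)=O(\lambda^{-1/2})$. So this term is negligible too. ∎

We now compose corrugations. Splitting $\beta$ into many small pieces, at widely separated frequencies, gives the endpoint exponent $1/2$.

**Proposition 3.** *Let $\beta$ be a smooth 1-form, let $\mathcal K\subset\mathcal Z$ be compact, and let $\varepsilon,\eta>0$. Let $\mathcal B\subset\mathcal J$ be a $C^{1/2}$-bounded set of sections with values in $\mathcal K$. There are a smooth map $\Phi:\mathcal Z\to\mathcal Z$ covering the identity and an affine operator $R$ such that*
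$$\kappa(\Phi J)=\kappa(J)+\beta+R(J)\quad\text{for all }J\in\mathcal J,$$
*with $|R|_{\mathcal K}<\eta$ and $\|\Phi J-J\|_{C^{1/2}}<\varepsilon$ for all $J\in\mathcal B$.*

*Proof.* Any Darboux coordinate becomes $y_1$ after a linear symplectic change of coordinates. By a partition of unity, $\beta$ is therefore a sum of $m$ forms $a\,dy_1$, each compactly supported in its own chart. Fix these forms, their cutoffs $\chi$, and a compact neighbourhood $\mathcal K'$ of $\mathcal K$.

Repeat this list $N$ times and take $\delta=N^{-1/2}$. For $1\le k\le mN$, let $\mathcal C_k$ and $R_k$ be given by Proposition 2 for the $k$-th form, at a frequency $\lambda_k$. Put
$$\Phi_0=\mathrm{id},\qquad\Phi_k=\mathcal C_k\circ\Phi_{k-1},\qquad\Phi=\Phi_{mN},\qquad R=\sum_kR_k\circ\Phi_{k-1}.$$
The identity for $\kappa$ holds for any frequencies, since $N\delta^2=1$.

Choose the frequencies successively, starting from $\lambda_0=1$. With $\Phi_{k-1}$ fixed, take $\lambda_k\ge4\lambda_{k-1}$ so large that
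$$\Phi_k(\mathcal K)\subset\operatorname{int}\mathcal K',\qquad |R_k\circ\Phi_{k-1}|_{\mathcal K}<2^{-k}\eta,\qquad \lambda_k^{-1/2}\sup_{J\in\mathcal B}\|\Phi_{k-1}J\|_{C^{1/2}}\le2^{-k}.$$
Then $|R|_{\mathcal K}<\eta$.

For $J\in\mathcal B$, let $w_k=\Phi_kJ-\Phi_{k-1}J=\Psi(\Phi_{k-1}J,\sigma_k,\tau_k)$. By (9), $|w_k|\le C\delta\lambda_k^{-1/2}$. For points $q,q'$ at small distance $t$,
$$|w_k(q)-w_k(q')|\le C\delta\min\big(\lambda_k^{1/2}t,\ \lambda_k^{-1/2}\big)+C\delta\,2^{-k}t^{1/2}.$$
The first term comes from the variation of $(\sigma_k,\tau_k)$, and the second from that of $\Phi_{k-1}J$. The constant $C$ depends only on $\mathcal K'$ and the original list, and not on $N$ or $k$.

Because $\lambda_k\ge4\lambda_{k-1}$, we have
$$\sum_k\lambda_k^{-1/2}\le1,\qquad\sum_k\min\big((\lambda_kt)^{1/2},(\lambda_kt)^{-1/2}\big)\le4 .$$
Summing over $k$ gives $\|\Phi J-J\|_{C^{1/2}}\le C'N^{-1/2}$, with $C'$ independent of $N$. Take $N$ large. ∎

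## 4. Stable local surjectivity

Fix $p=4n$, so that $W^{1,p}\subset C^{1/2}$. Given $J\in\mathcal J$, let $\mathcal K=\{J_h:|h|\le1\}\subset\mathcal Z$. For a vector field $V$ and an affine operator $R$, put
$$J[V]=J_{P_JV},\qquad F_R(V)=A_J(P_JV)-d\operatorname{div}V+R(J[V]).$$

**Proposition 4.** *Let $J$ be regular. For every sufficiently small $r>0$ there is $\eta>0$ with the following property. If $|R|_{\mathcal K}\le\eta$ and $\gamma$ is a smooth 1-form with $\|\gamma\|_{L^p}\le\eta$, then the equation*
$$F_R(V)=\gamma$$
*has a unique solution with $\|V\|_{W^{2,p}}\le r$. This solution is smooth, and $DF_R(V):W^{2,p}\to L^p$ is invertible.*

*Proof.* Both $A_J(h)$ and $R(J_h)$ are affine in the first derivatives of $h$, and $W^{1,p}\subset C^0$. So $F_R:W^{2,p}\to L^p$ is a $C^1$ map. On a fixed small ball, where $|P_JV|\le1$, we have
$$\|F_R(V)-F_0(V)\|_{L^p}+\|DF_R(V)-DF_0(V)\|\le C|R|_{\mathcal K}. \tag{10}$$
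This estimate uses only fibre derivatives of the coefficients of $R$.

We have $F_0(0)=0$ and $DF_0(0)=\square:=L_JP_J-d\operatorname{div}$. Identify vectors and covectors using $g_J$. By (6), $\square$ is formally self-adjoint and strongly elliptic, and
$$\int(\square V)(V)=\int|P_JV|^2+(\operatorname{div}V)^2 .$$
Its kernel is $\mathfrak k(J)=0$. So $\square:W^{2,p}\to L^p$ is invertible. Put $b=\|\square^{-1}\|$.

Take $r$ so small that $\|DF_0(V)-\square\|\le1/(4b)$ on the closed ball of radius $r$. By (10), for small $\eta$ we have on this ball
$$\|DF_R(V)-\square\|\le\frac1{2b},\qquad\|F_R(0)-\gamma\|_{L^p}\le\frac r{2b}.$$
Then $V\mapsto V-\square^{-1}(F_R(V)-\gamma)$ is a contraction of the ball into itself. This gives existence and uniqueness. The first inequality also shows that $DF_R(V)$ is invertible.

Locally the equation reads
$$a^{ij}(u,V,\partial V)\,\partial_i\partial_jV=f(u,V,\partial V),$$
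with $a^{ij}$ and $f$ smooth. For small $r$ and $\eta$, the leading coefficients are uniformly close to those of $\square$, so the system is strongly elliptic. Since $V\in W^{2,p}\subset C^{1,1/2}$, we may regard it as a linear system with $C^{1/2}$ coefficients and right side. Schauder theory gives $V\in C^{2,1/2}$, and iteration gives $V\in C^\infty$. ∎

## 5. Producing regular structures

Let $K$ be a compact subset of an open set $O\subset M$. Choose finitely many Darboux charts $U_i\subset O$, cutoffs $\chi_i\in C_c^\infty(U_i)$, and phases $\psi_i=c_iy_1$ on $U_i$ with constants $c_i>0$, such that:

* at each point of $K$, the covectors $d\psi_i$ with $\chi_i\neq0$ span the cotangent space;
* $d\psi_i\ne\pm d\psi_j$ everywhere on $\operatorname{supp}\chi_i\cap\operatorname{supp}\chi_j$, for $i\ne j$.

For the first condition, use each chart $2n$ times, with each coordinate in turn as $y_1$. For the second, let the $c_i$ increase rapidly.

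For $J\in\mathcal J$, put $k_i(J)=\chi_i\,\partial_\tau T_{0,\tau}J|_{\tau=0}$, computed in $U_i$. This is a section of $E_J$, nonzero wherever $\chi_i\neq0$. By (8), $d\psi_i\circ k_i(J)=0$. For $\zeta\in[0,1]$ define
$$W_\lambda(J,\zeta)=J_h,\qquad h=\zeta\lambda^{-1}\sum_i\sin(\lambda\psi_i)\,k_i(J).$$
As $\lambda\to\infty$, these structures stay bounded in $C^1$ and converge uniformly to $J$. Hence they converge to $J$ in $C^{1/2}$.

**Lemma 5.** *Suppose $J^m\to J$ in $C^\infty$, $\zeta_m\to\zeta$ and $\lambda_m\to\infty$. Let $V_m\in\mathfrak k(W_{\lambda_m}(J^m,\zeta_m))$ have unit $L^2$ norm. Then a subsequence converges in $L^2$ to a nonzero $V\in\mathfrak k(J)$ with $\zeta V=0$ on $K$.*

*Proof.* Write $\tilde J^m=W_{\lambda_m}(J^m,\zeta_m)$ and $k_i=k_i(J)$. Uniformly, $\tilde J^m\to J$ and
$$\partial\tilde J^m=\partial J+2\zeta\sum_i\cos(\lambda_m\psi_i)\,d\psi_i\otimes k_iJ+o(1).$$
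The equation $P_{\tilde J^m}V_m=0$ therefore gives
$$P_JV_m=\zeta\sum_i\cos(\lambda_m\psi_i)\,d\psi_i(V_m)\,k_iJ+o(1)\big(|V_m|+|\nabla V_m|\big).$$
By (7), $V_m$ is bounded in $W^{1,2}$. Pass to a subsequence converging weakly in $W^{1,2}$ and strongly in $L^2$, with limit $V\neq0$. Put $\ell_i=d\psi_i(V)\,k_iJ$. Then
$$P_JV_m=\zeta\sum_i\cos(\lambda_m\psi_i)\,\ell_i+o(1)\quad\text{in }L^2. \tag{11}$$
The right side tends weakly to zero by the Riemann–Lebesgue lemma. So $P_JV=0$, and $V$ is smooth. Also $\operatorname{div}V=0$, since the volume form is fixed. Thus $V\in\mathfrak k(J)$.

Now pair (11) with $\cos(\lambda_m\psi_j)\ell_j$. Since $d\psi_j\circ\ell_j=0$, formulas (5) and (6) turn the left side into
$$\int\cos(\lambda_m\psi_j)\,(L_J\ell_j)(V_m),$$
which tends to zero. On the right side, the terms with $i\ne j$ tend to zero because $d(\psi_i\pm\psi_j)\ne0$. The term $i=j$ tends to $\frac\zeta2\int|\ell_j|^2$. Hence $\zeta\ell_j=0$ for all $j$. The spanning condition gives $\zeta V=0$ on $K$. ∎

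In particular, if no nonzero element of $\mathfrak k(J)$ vanishes identically on $K$, then $W_\lambda(J,1)$ is regular for all large $\lambda$. Taking $K=M$ shows that regular structures are $C^{1/2}$-dense in $\mathcal J$.

## 6. Proofs of Theorem A and Corollary B

**Proof of Theorem A.** By §5, choose a regular $J$ with $\|J-J_0\|_{C^{1/2}}<\varepsilon/3$. By (4), there is a smooth 1-form $\beta'$ with $\kappa(J)+\beta'=\kappa(J_0)+\beta$.

Choose $r$ as in Proposition 4, so small that $\|J[V]-J\|_{C^{1/2}}<\varepsilon/3$ whenever $\|V\|_{W^{2,p}}\le r$. Let $\eta$ be the corresponding constant. Apply Proposition 3 to $\beta'$, $\mathcal K$, $\varepsilon/3$, $\eta$ and
$$\mathcal B=\{J[V]:V\text{ smooth},\ \|V\|_{W^{2,p}}\le r\}.$$
Exact forms act trivially on $\kappa$. So by (4), every smooth $V$ satisfies
$$\kappa\big(\Phi(J[V])\big)=\kappa(J)+\beta'+F_R(V). \tag{12}$$
Proposition 4 gives a smooth $V$ in the ball with $F_R(V)=0$. Then $J'=\Phi(J[V])$ is smooth and compatible, with
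$$\kappa(J')=\kappa(J_0)+\beta,\qquad\|J'-J_0\|_{C^{1/2}}<\varepsilon.$$

Now suppose a finite group $G$ preserves the data. We may assume that it acts effectively, and we use invariant norms. The set $M^*$ where $G$ acts freely is open and has full measure. Use only charts in $M^*$ whose $G$-translates are disjoint, and perform each construction on all translates simultaneously, with the same frequency.

Since $\mathfrak k(J_0)$ is finite-dimensional, there is a compact $K\subset M^*$ on which none of its nonzero elements vanishes identically. So §5 gives an invariant regular $J$, and $\beta'$ is then invariant.

Once $\eta$ is fixed, use an invariant cutoff to write $\beta'=\beta''+\gamma$, with $\beta''$ compactly supported in $M^*$ and $\|\gamma\|_{L^p}\le\eta$. Apply Proposition 3 to $\beta''$, obtaining equivariant $\Phi$ and $R$. Then solve $F_R(V)=\gamma$. By uniqueness $V$ is invariant, and $\Phi(J[V])$ is the required invariant structure. ∎

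**Proof of Corollary B.** In each case necessity is clear. Fix $J_0\in\mathcal J$.

For (1), the form $(f-s_{J_0})\omega^n$ has integral zero, so it is exact. Wedge product with $\omega^{n-1}$ is an isomorphism from 1-forms to $(2n-1)$-forms. Hence $(f-s_{J_0})\omega^n=2n\,d\beta\wedge\omega^{n-1}$ for some $\beta$. Apply Theorem A.

For (2), write $c\,\omega-\rho_{J_0}=d\beta$ and apply Theorem A.

For (3), the bundle $K_{J_0}^{-1}$ is trivial. So $\kappa(J_0)+\beta$ is the class of the trivial connection for some $\beta$. Theorem A then gives a $J$ with a parallel complex volume form. ∎

## 7. Proof of Theorem C

### 7.1. Optimality of the exponent

Suppose $J^m\to J$ in $C^\theta$, with all structures smooth and $\theta>1/2$. In a Darboux chart, the Siegel coordinates converge locally in $C^\theta$.

Functions in $C^\theta$ with a fixed compact support embed continuously in $W^{1/2,2}$. By Plancherel's theorem,
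$$\Big|\int f\,\partial_ig\Big|\le C\|f\|_{W^{1/2,2}}\|g\|_{W^{1/2,2}}.$$
After inserting cutoffs, it follows that $\operatorname{tr}(H^m dB^m)\to\operatorname{tr}(H\,dB)$ as distributions. By (3), $\rho_{J^m}\to\rho_J$ as distributions. This proves (1).

### 7.2. The space of regular solutions

We first show that the solution $J'=\Phi(J[V])$ constructed in §6 is regular. Let $Y\in\mathfrak k(J')$ and let $X$ be any smooth vector field. Write $\Phi(J[V+tX])=J'_{h(t)}$. By (4) and (12), the form
$$A_{J'}(h(t))-F_R(V+tX)+F_R(V)$$
is closed with periods in $2\pi\mathbb Z$. It depends continuously on $t$ and vanishes at $t=0$, so it is exact. Pair it with the divergence-free field $Y$ and differentiate at $t=0$. By (6),
$$\int\big(DF_R(V)X\big)(Y)=\int\big(L_{J'}\dot h(0)\big)(Y)=0. \tag{13}$$
Since $DF_R(V)$ is onto $L^p$ and smooth fields are dense in $W^{2,p}$, we get $Y=0$.

Now let $(J_z)_{z\in S^{k-1}}$ be a continuous family of regular elements of $\mathcal J_\rho$, with $k\ge1$. We must extend it over the unit ball $D^k$. As $\mathcal J$ is contractible, it extends to a family in $\mathcal J$ with $J_z=J_{z/|z|}$ for $|z|\ge1/2$.

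Choose a continuous $\zeta:D^k\to[0,1]$ equal to $1$ for $|z|\le1/2$ and to $0$ for $|z|\ge2/3$. Take $K=M$ in §5. For large $\lambda$, all the structures $W_\lambda(J_z,\zeta(z))$ are regular. Otherwise Lemma 5 would give a point $z$ with $\mathfrak k(J_z)\neq0$ and $\zeta(z)=0$, whereas $J_z$ is regular wherever $\zeta(z)=0$. Replace the family by this regular one.

Put $\beta_z=d^*\mathbb G(\rho-\rho_{J_z})$, where $\mathbb G$ is the Green operator of a fixed metric. Then $d\beta_z=\rho-\rho_{J_z}$, and $\beta_z=0$ for $|z|\ge2/3$. Decompose $\beta_z$ as in Proposition 3, using a fixed partition of unity. Multiply the cutoffs $\chi$ by a nonnegative continuous function of $z$ equal to $1$ for $|z|\le2/3$ and to $0$ for $|z|=1$.

All the data are continuous in $z$ in the $C^\infty$ topology, and $D^k$ is compact. So $r$, $\eta$ and the frequencies can be chosen independently of $z$. We obtain $\Phi_z$, $R_z$ and solutions $V_z$ of $F_{R_z}(V_z)=0$.

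The contraction principle makes $V_z$ continuous in $W^{2,p}$. Schauder estimates bound it in every $C^l$, uniformly in $z$, so it is continuous in $C^\infty$. Thus $\Phi_z(J_z[V_z])$ is a continuous family of regular elements of $\mathcal J_\rho$. For $|z|=1$ we have $\Phi_z=\mathrm{id}$, $R_z=0$ and $V_z=0$, so the boundary values are unchanged. This proves (2).

### 7.3. Noncompact manifolds

Propositions 2 and 3 apply unchanged to compactly supported forms. Estimate (7) and Lemma 5 apply to fields supported in a fixed compact set.

For a compact smooth domain $D$, call $J$ *regular on $D$* if no nonzero element of $\mathfrak k(J)$ is supported in $D$. In that case the self-adjoint Dirichlet problem
$$\square:W^{2,p}(D)\cap W_0^{1,p}(D)\to L^p(D)$$
is invertible. Indeed, a kernel element satisfies $P_JV=0$ and $\operatorname{div}V=0$. Its extension by zero solves these equations weakly on $M$, so it lies in $\mathfrak k(J)$ and vanishes. The proof of Proposition 4 therefore works on $D$ with Dirichlet conditions, and gives solutions smooth in the interior.

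Exhaust $M$ by compact smooth domains $D_j\subset\operatorname{int}D_{j+1}$, with $D_{-1}=D_0=\emptyset$. Starting from $J_0$, we construct $J_j\in\mathcal J$ and 1-forms $\beta_j$ such that
$$\rho=\rho_{J_j}+d\beta_j,\qquad\beta_j=0\text{ on }D_j,\qquad J_j\text{ is regular on }D_j .$$

Given $J_j$ and $\beta_j$, put $D=D_{j+2}$ and $O=\operatorname{int}D\setminus D_j$. The elements of $\mathfrak k(J_j)$ supported in $D$ form a finite-dimensional space. No nonzero one vanishes identically on $O$, so the same holds for some compact $K\subset O$. By Lemma 5, an arbitrarily $C^0$-small change of $J_j$, compactly supported in $O$, gives a $J$ that is regular on $D$. By (4), $\rho=\rho_J+d\beta'$ with $\beta'=0$ on $D_j$.

Choose $\phi\in C_c^\infty(\operatorname{int}D)$ equal to $1$ near $D_{j+1}$. Proceed as in §6 with the form $\phi\beta'$, using charts in $\operatorname{int}D$ that avoid a fixed neighbourhood of $D_{j-1}$. This gives $\Phi$, $R$ and a solution of $F_R(V)=0$ on $D$ with $\|V\|_{W^{2,p}}\le r$. Set
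$$J_{j+1}=\Phi(J[\phi V]),\qquad\beta_{j+1}=(1-\phi)\beta'-F_R(\phi V).$$
By (12), with $\phi\beta'$ in place of $\beta'$, we have $\rho=\rho_{J_{j+1}}+d\beta_{j+1}$. Also $\beta_{j+1}=0$ on $D_{j+1}$. The argument for (13), with variations $\phi X$ and with $Y$ supported in $D_{j+1}$, shows that $J_{j+1}$ is regular on $D_{j+1}$.

Near $D_{j-1}$ we have $\Phi=\mathrm{id}$ and $R=0$, so there $V$ solves the fixed elliptic system $F_0(V)=0$. Interior Schauder estimates and interpolation show that $V\to0$ in $C^\infty(D_{j-1})$ as $r\to0$. Moreover $J_{j+1}=J_j$ outside $D$. We can therefore arrange
$$\|J_{j+1}-J_j\|_{C^j(D_{j-1})}<2^{-j},\qquad|J_{j+1}-J_j|<2^{-j-1}\varepsilon\ \text{ on }M .$$

The sequence converges in $C^\infty_{\rm loc}$ to an almost complex structure $J_\infty$. The form $\omega(\cdot,J_\infty\cdot)$ is symmetric, nonnegative and nondegenerate, so $J_\infty$ is compatible. It satisfies $\rho_{J_\infty}=\rho$ and $|J_\infty-J_0|<\varepsilon$. This proves (3). ∎
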